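\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Fb}{\overline{\mathbb{F}}_q}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\hh}{\hat h}

\begin{document}

\title{On uniform Mordell--Lang bounds for Drinfeld modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be a Drinfeld module of generic characteristic, $X$ a subvariety of $\mathbb{G}_a^g$ and $\Gamma$ a $\phi$-submodule of finite rank $\rho$. We bound the number of cosets in $X$ that are needed to cover $X\cap\Gamma$ in terms of $\phi$, $g$, $\deg X$ and $\rho$ alone. Away from translates of algebraic subgroups the number of points is at most $c^{\rho+1}$, as in the theorems of Evertse--Schlickewei--Schmidt and R\'emond in characteristic zero. The main step is to show that the large heights of differences from a fixed isolated point of the intersection occupy a number of dyadic intervals that is polynomial in $\rho$.
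\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and results}

Let $\phi$ be a Drinfeld $\Fq[t]$-module of generic characteristic over an algebraically closed field $\Omega$, acting diagonally on $\Omega^g$. By a \emph{coset} we mean a translate of a connected algebraic subgroup of $\Omega^g$ that is stable under $\phi$. Denis \cite{denis} conjectured that, for every subvariety $X$ of $\Omega^g$ and every submodule $\Gamma$ of finite rank $\rho$, the set $X\cap\Gamma$ is covered by finitely many cosets that lie in $X$.

In characteristic zero one knows much more than finiteness. Evertse, Schlickewei and Schmidt \cite{ESS} (for linear subvarieties of tori) and R\'emond \cite{remond} (for subvarieties of a fixed abelian variety) gave bounds of the shape $c^{\rho+1}$ that involve neither the height of $X$ nor any field of definition. The dependence of $c$ on the moduli of the abelian variety was later removed in \cite{DGH,kuhne,GGK}.

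This article concerns the corresponding uniformity problem for $\phi$: can the number of cosets be bounded in terms of the degree of $X$ and the rank of $\Gamma$? We show that it can. Write $\cV(D)$ for the collection of closed subsets of $\Omega^g$ that are cut out by polynomials of degree at most $D$. It contains every subvariety of degree at most $D$.

\begin{introtheorem}[Theorem \ref{main}(i)]\label{th1}
There is a constant $c=c(\phi,g,D)$ such that, for every $X\in\cV(D)$ and every submodule $\Gamma$ of $\Omega^g$ of finite rank $\rho$, the set $X\cap\Gamma$ is covered by at most $\exp((\rho+2)^c)$ cosets that lie in $X$.
\end{introtheorem}

This contains Denis's conjecture for the powers of $\phi$, but our interest is in the bound. It can be sharpened once one removes the algebraic subgroups that are not submodules. Let $X^\circ$ be the complement in $X$ of all positive dimensional cosets in $X$, and let $X^{\circ\circ}\subset X^\circ$ be the complement of all translates of positive dimensional algebraic subgroups in $X$.

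\begin{introtheorem}[Theorem \ref{main}(ii)]\label{th2}
There is a constant $c=c(\phi,g,D)$ such that $|X^{\circ\circ}\cap\Gamma|\le c^{\rho+1}$ for all $X$ and $\Gamma$ as above.
\end{introtheorem}

Theorem \ref{th2} applies to all of $X$ if $X$ is an irreducible curve that is not a translate of a subgroup. For example, for any $\lambda\ne0$ the equation $xy=\lambda$ has at most $c^{\rho+1}$ solutions in a rank $\rho$ submodule of the square of the Carlitz module, where $c$ depends only on $q$. For algebraic points, the bounds on isolated points persist when $\Gamma$ is enlarged by all points of sufficiently small height, as in Poonen's `Mordell--Lang plus Bogomolov' \cite{poonen} (see Theorem \ref{algebraic}).

Both theorems rest on the following property of the canonical height $\hh$, which is defined on points over the field $\Kb$ of \S\ref{heights}. The usual division of $\Gamma$ into narrow cones could only give a bound that is exponential in $\rho$.

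\begin{introtheorem}[Theorem \ref{scales}]\label{th3}
There is a constant $c=c(\phi,g,D)$ with the following property. If $X$ and $\Gamma$ are as above and defined over $\Kb$, and $x_0\in X^\circ\cap\Gamma$, then at most $(\rho+2)^c$ intervals $[2^i,2^{i+1})$ with $i\ge0$ contain a number $\hh(x-x_0)$ with $x\in X^\circ\cap\Gamma$.
\end{introtheorem}

Let us compare these results with earlier work. The case $\rho=0$ of Denis's conjecture is a theorem of Scanlon \cite{scanlon}, and we use it. For recent results on torsion points of other $t$-modules see \cite{BNS,MM}. Ghioca \cite{ghioca1,ghioca2} proved finiteness when $X=X^{\circ\circ}$ and $\phi$ cannot be defined over the algebraic closure of $\Fq(t)$. Ghioca and Tucker \cite{GT} treated finitely generated modules of rank one by the method of Skolem and Chabauty. These arguments do not bound the intersection in terms of $\rho$. In special characteristic there is a uniformity statement of Ghioca and Scanlon \cite[\S5]{GS}. Like the arguments of \cite{AV,hrushovski}, it relies on inseparable isogenies, whereas in generic characteristic every $\phi_a$ with $a\neq 0$ is separable.

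We find the missing inseparability at the infinite place. Following Drinfeld and Yu \cite{yu}, one can write $\phi_t=u\tau^ru^{-1}$ for a power series $u$ in the inverse of the Frobenius $\tau$. After extracting roots, points of $\Gamma$ of very different sizes become, up to small errors, values of one linear map at points built from Frobenius twists of $u$. An equation of bounded degree can rarely distinguish such a point from the point built in the same way from a Galois conjugate of $u$. By a theorem of Zywina \cite{zywina}, these conjugates include the multiples of $u$ by all scalars near $1$. An interpolation argument then shows that multiplication by these scalars usually preserves the property of lying on a subvariety of small height. This takes the place of Vojta's inequality.

Our results fall short of the strongest statement in characteristic zero in two respects. The constants depend on $\phi$ (and we do not compute them), and we do not know whether the bound in Theorem \ref{th1} can be replaced by $c^{\rho+1}$. It cannot be subexponential (see Remark \ref{sharp}).

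The article is arranged as follows. In \S\ref{families} we collect some facts about the family $\cV(D)$. The interpolation argument is given in \S\ref{frobenius} and is used in \S\ref{large} to prove Theorem \ref{th3}. We treat points of small height in \S\ref{small}, and in \S\ref{counting} we deduce Theorems \ref{th1} and \ref{th2}.

\subsection{Notation and conventions}

\subsubsection{}
We set $A:=\Fq[t]$, $F:=\Fq(t)$ and $F_\infty:=\Fq((1/t))$, with $|t|=q$. We write $\tau$ for the $q$-th power map and fix
$$\phi_t=\kappa_0+\kappa_1\tau+\cdots+\kappa_r\tau^r\in\Omega\{\tau\},$$
where $r\ge1$, $\kappa_r\ne0$ and $\theta:=\kappa_0$ is transcendental over $\Fq$. We abbreviate $\phi_a(x)$ to $a\cdot x$. This action, and the maps $x\mapsto x^{q^e}$ for $e\in\mathbb{Z}$, are applied to vectors coordinatewise. The rank of an $A$-module $\Gamma$ is $\dim_F(\Gamma\otimes_AF)$.

Varieties are identified with their sets of points. An \emph{algebraic submodule} is a connected closed subgroup that is stable under $A$.

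\subsubsection{}\label{heights}
Set $K_0:=\Fq(\kappa_0,\dots,\kappa_r)$ and extend $\theta$ to a transcendence basis $\theta,\xi_1,\dots,\xi_s$ of $K_0$. Let $k$ be the algebraic closure of $\Fq(\xi_1,\dots,\xi_s)$ in $\Omega$. Then $K:=kK_0$ is the function field of a curve over $k$, and $\theta\notin k$. Its algebraic closure $\Kb\subset\Omega$ is countable, and is also the algebraic closure of $K_0$.

If $L/K$ is finite and $x\in L^n$, we set
$$h(x):=\frac1{[L:K]}\sum_v\log\|x\|_v,\qquad \|x\|_v:=\max(1,|x_1|_v,\dots,|x_n|_v),$$
where $v$ runs over the places of $L/k$ and $\log|\cdot|_v=-\ord_v$. Then $h(x^{q^e})=q^eh(x)$ and $h(x,y)\le h(x)+h(y)$. If the coordinates of $y$ are polynomials over $\Fq$ of degree at most $\Delta$ in those of $x$, then $h(y)\le\Delta h(x)$. Since all places are non-archimedean, estimates of this kind do not depend on the number of coordinates.

The canonical height $\hh(x):=\lim_n q^{-rn}h(t^n\cdot x)$ on $\Kb^g$ satisfies
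$$\hh=h+O(1),\qquad \hh(x+y)\le\hh(x)+\hh(y),\qquad \hh(a\cdot x)=|a|^r\hh(x).$$
It therefore extends to $\Kb^g\otimes_AF$, where the last formula holds for all $a\in F$. For a finite set $\Sigma$ we set $\diam\Sigma:=\max_{x,y\in\Sigma}\hh(x-y)$. For a submodule $\Gamma$ of $\Kb^g$ we set
$$\Gamma_\epsilon:=\{x\in\Kb^g:\hh(x-\gamma)\le\epsilon\text{ for some }\gamma\in\Gamma\}.$$
A \emph{dyadic interval} is an interval $[2^i,2^{i+1})$ with $i\in\mathbb{Z}$.

\subsubsection{}
We fix positive integers $g$ and $D$ and set $m:=\binom{g+D}{g}$. The constants implied by $\ll$ and $O(\cdot)$ depend only on $\phi$, $g$ and $D$. {\it Except in \S\ref{cosets} and Theorem \ref{main} (with its proof and the remarks following it), all points and varieties are taken over $\Kb$.}

\section{Subvarieties of bounded degree}\label{families}

In this section we record some elementary properties of $\cV(D)$. We use freely that a condition expressible in the first order language of algebraically closed fields is constructible. This applies to finiteness, dimension, local dimension and Zariski closure in a constructible family.

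\subsection{Heights in families}

\begin{lemma}\label{machine}
For each constructible subset $Z$ of $\Af^a\times\Af^b$ there is a constant $C$ with the following properties for all $y\in\Kb^a$.
\begin{itemize}
\item[(i)] If the fibre $Z_y$ is finite, then all its points have height at most $C(h(y)+1)$.
\item[(ii)] If $Z_y$ is non-empty, then it has a point of height at most $C(h(y)+1)$.
\end{itemize}
\end{lemma}

\begin{proof}
By Noetherian induction, the set of $y$ with finite fibre is a finite union of locally closed affine sets over each of which every coordinate on $Z$ satisfies a monic equation with regular coefficients. The values of these coefficients at $y$ have height at most a constant times $h(y)+1$, and the height of a root of a monic polynomial is at most that of its coefficient vector. This gives (i).

By spreading out closed points of generic fibres, and Noetherian induction again, one finds a constructible subset of $Z$ with finite fibres and the same image in $\Af^a$. Thus (ii) follows from (i).
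\end{proof}

Each $X\in\cV(D)$ is the zero set of $m$ polynomials of degree at most $D$. We define $h(X)$ to be the infimum of the heights of the resulting coefficient vectors in $\Kb^{m^2}$. (The relevant $D$ will be clear from the context.) The collection $\cV(D)$ is stable under translations and intersections, and
\begin{equation}\label{translate}
h(X+y)\le h(X)+Dh(y),\qquad h(X\cap X')\le h(X)+h(X').
\end{equation}
A strictly increasing chain of non-empty members of $\cV(D)$ has at most $m$ terms. We write $\cV(D,d)$ for the collection of members of dimension at most $d$, and $X(\Sigma)$ for the smallest member of $\cV(D)$ that contains a set $\Sigma$.

\begin{lemma}\label{cramer}
Let $\Sigma\subset\Kb^n$ consist of points with $h(x)\le R$, and set $J:=\binom{n+\Delta}{n}$. The space of polynomials of degree at most $\Delta$ that vanish on $\Sigma$ has a basis whose coefficients, taken together, have height at most $J\Delta R$. In particular, if $n=g$, then $h(X(\Sigma))\le mDR$.
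\end{lemma}

\begin{proof}
The space is the kernel of a matrix with at most $J$ linearly independent rows, each of height at most $\Delta R$. By Cramer's rule it has a basis whose non-zero coefficients are, up to sign, maximal minors of this matrix.
\end{proof}

\subsection{Cosets}\label{cosets}

In this subsection we work over $\Omega$. For a closed subgroup $G$ of $\Omega^g$ we set
$$G^\flat:=\{x\in\Omega^g: a\cdot x\in G\text{ for all }a\in A\text{ with }\deg a\le g\}.$$

\begin{lemma}\label{coset lemma}\
\begin{itemize}
\item[(i)] The identity component of $G^\flat$ is the largest algebraic submodule in $G$.
\item[(ii)] The conditions $x\in X^\circ$ and $x\in X^{\circ\circ}$ on $x$ and on the coefficients of $X\in\cV(D)$ are constructible, and are defined over $\Kb$ independently of $\Omega$.
\item[(iii)] There is a finite set $\mathcal{B}$ of algebraic submodules, depending only on $\phi$, $g$ and $D$, such that every maximal coset in every $X\in\cV(D)$ is a translate of a member of $\mathcal{B}$.
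\end{itemize}
\end{lemma}

\begin{proof}
Every submodule of $G$ lies in $G^\flat$, so for (i) we may assume that $G^\flat$ is infinite. Define $G_l$ like $G^\flat$ but with the condition $\deg a\le l$. Then $g\ge\dim G_0\ge\cdots\ge\dim G_g\ge1$, so $G_l$ and $G_{l+1}$ have the same identity component $B$ for some $l<g$. As $t\cdot G_{l+1}\subset G_l$ and $G_l$ is stable under $\Fq$, the group $B$ is a submodule. Hence $B\subset G^\flat\subset G_l$, which proves (i).

Suppose next that $x+G'\subset X$ for a subgroup $G'$ and some $X\in\cV(D)$. Set
$$W:=\bigcap_{y\in G'}(X-y),\qquad G:=\bigcap_{w\in W}(W-w)=\{y:W+y\subset W\}.$$
Then $G$ is closed under addition, and so is a subgroup. It belongs to $\cV(D)$ and contains $G'$, and $x+G\subset X$. Thus a point $x$ of $X$ lies outside $X^{\circ\circ}$ if and only if $x+G\subset X$ for an infinite subgroup $G\in\cV(D)$. It lies outside $X^\circ$ if and only if one can choose such a $G$ with $G^\flat$ infinite. This proves (ii).

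It also shows that every maximal coset is a translate of the identity component of $G^\flat$ for some subgroup $G\in\cV(D)$. Now any algebraic submodule $B$ has a surjective coordinate projection onto $\Omega^{\dim B}$ with finite kernel. Its torsion points are therefore dense, and so $B$ is defined over the countable field $\Kb$. The constructible set of coefficient vectors of subgroups in $\cV(D)$ is thus divided, according to the identity component of $G^\flat$, into countably many constructible subsets. We may assume that $\Omega$ is uncountable, and then only finitely many of these subsets are non-empty. This proves (iii).
\end{proof}

We shall often use the obvious fact that $Y\cap X^\circ\subset Y^\circ$ and $Y\cap X^{\circ\circ}\subset Y^{\circ\circ}$ whenever $Y\subset X$.

\section{Frobenius twists and the infinite place}\label{frobenius}

The aim of this section is to prove Theorem \ref{transport}, which is the main new ingredient of the article.

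\subsection{Multiplication by scalars near one}\label{setup}

Fix $d$ with $0\le d\le g$, and for $x\in\Kb^g$ set
$$\delta(x):=\inf\{h(X):X\in\cV(D,d),\ x\in X\}.$$
By (\ref{translate}), and since Frobenius preserves dimensions, one has
\begin{equation}\label{delta}
\delta(x+y)\le\delta(x)+Dh(y),\qquad\delta(x^{q^e})=q^e\delta(x).
\end{equation}

A \emph{frame} consists of points $P_1,\dots,P_\rho$ of $\Kb^g$, with $\rho\ge1$, and a real number $H\ge1$ such that $\hh(P_i)\le H$ for all $i$. Given a frame and $n\ge0$ we set
$$\Lambda_n:=\Big\{\sum_ia_i\cdot P_i: a_i\in A,\ \deg a_i\le n\Big\},\qquad H_n:=q^{rn}H.$$
Note that $\hh(x)\le\rho H_n$ for $x\in\Lambda_n$.

\begin{theorem}\label{transport}
There are positive integers $j_0$ and $c_0$, depending only on $\phi$, $g$ and $D$, with the following property. Suppose given a frame and a real number $T\ge2\rho$ with $H\ge T^{c_0}$. Let $j\ge j_0$ and let $b\in A$ satisfy $\deg(b-t^j)\le j-j_0$. Then, for all but at most $T^{c_0}$ integers $n\ge j$, the implication
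$$\delta(t^j\cdot w)<T^{-c_0}H_n\ \Longrightarrow\ \delta(b\cdot w)<T^{-1}H_n$$
holds for every $w\in\Lambda_{n-j}$.
\end{theorem}

The proof will be given in \S\ref{pf transport}.

\subsection{The series $u$}

The homomorphism $\phi$ extends continuously to an embedding $\beta\mapsto\phi_\beta$ of $F_\infty$ in the skew field $\Kb((\tau^{-1}))$. We always write series with their coefficients on the left.

There is a series $u=\sum_{i\ge0}u_i\tau^{-i}$ with $u_0\ne0$, $u_i\in K_0^{\rm sep}$ and $\phi_tu=u\tau^r$. Indeed, this identity amounts to the separable equations
\begin{equation}\label{recursion}
\kappa_ru_i^{q^r}=u_i-\sum_{l<r}\kappa_lu_{i+l-r}^{q^l}\qquad(i\ge0),
\end{equation}
where $u_i:=0$ for $i<0$. It follows that $\phi_\beta u=u\,\beta(\tau^r)$ for all $\beta\in F_\infty$.

For $N\ge1$ we set $\omega:=(u_0,\dots,u_{N-1})$ and $\kappa:=(\kappa_0,\dots,\kappa_r)$. If $\|\omega\|_v>1$, then (\ref{recursion}) gives $|\kappa_r|_v\|\omega\|_v^{q^r}\le\|\kappa\|_v\|\omega\|_v^{q^{r-1}}$. Hence
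\begin{equation}\label{omega}
h(\omega)\ll1\quad\text{independently of }N.
\end{equation}

For $\beta\in\Fq[[1/t]]$, right multiplication by $\beta(\tau^r)$ acts on the first $N$ coefficients of a series through a matrix $L_\beta$ over $\Fq$. One has $L_{\beta\beta'}=L_\beta L_{\beta'}$.

\begin{lemma}\label{homothety}
There is an integer $j_0\ge1$ with the following property. For every $\beta\in1+t^{-j_0}\Fq[[1/t]]$ there is an automorphism $\sigma$ of $\Kb$ over $\Fb$ such that $\sigma(\omega)=L_\beta\,\omega$ for all $N$.
\end{lemma}

\begin{proof}
The Weil group of $K_0$ consists of the $\sigma\in{\rm Gal}(K_0^{\rm sep}/K_0)$ that act on $\Fb$ by an integral power $\deg\sigma$ of Frobenius. Yu's representation of this group is the homomorphism $\sigma\mapsto\sigma(u)\tau^{\deg\sigma}u^{-1}$. Since $K_0$ is finitely generated and $\phi$ has generic characteristic, Zywina \cite[Th.~1.2]{zywina} shows that its image contains an open subgroup of the multiplicative group of the centralizer of ${\rm End}_{\Kb}(\phi)$ in $\Kb((\tau^{-1}))$.

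This centralizer contains $\phi(F_\infty)$. So for $\beta$ close to $1$ one has $\phi_\beta=\sigma(u)\tau^{\deg\sigma}u^{-1}$ for some $\sigma$. Comparing orders in $\tau^{-1}$ gives $\deg\sigma=0$, and thus $\sigma(u)=u\,\beta(\tau^r)$. Finally, $\sigma$ extends uniquely to $\Kb$.
\end{proof}

\begin{lemma}\label{truncation}
For each frame and each $N$ there is a $\Kb$-linear map $\ell:(\Kb^N)^\rho\to\Kb^g$ with the following property. If $n\ge0$ and $x=\sum_ia_i\cdot P_i$ with $\deg a_i\le n$, then
$$h\Big(x^{q^{-rn}}-\ell\big((L_{a_i/t^n}\,\omega^{q^{-rn}})_{1\le i\le\rho}\big)\Big)\ll\rho q^{-N}H+1.$$
\end{lemma}

\begin{proof}
For a power series $f$ in $\tau^{-1}$, let $[f]$ be the operator on $\Kb^g$ obtained by deleting the terms in $\tau^{-l}$ with $l\ge N$. Define
$$\ell\big((U_{i,l})_{i,l}\big):=\sum_{i=1}^\rho\sum_{l<N}U_{i,l}\,[\tau^{-l}u^{-1}](P_i).$$
With $\beta_i:=a_i/t^n$ one has
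$$\tau^{-rn}\phi_{a_i}=\big(\tau^{-rn}\,u\,\beta_i(\tau^r)\,\tau^{rn}\big)\,u^{-1},$$
and the first $N$ coefficients of the series in parentheses are $L_{\beta_i}\omega^{q^{-rn}}$. The value of $\ell$ in the statement is therefore $\sum_i[\tau^{-rn}\phi_{a_i}](P_i)$.

Write $\tau^{-rn}\phi_{a_i}=\sum_{l=0}^{rn}e_{i,l}\tau^{-l}$. The difference to be estimated is then
$$y=\sum_i\sum_{l\ge N}e_{i,l}P_i^{q^{-l}}.$$
By induction on $n$, the coefficients of $\phi_{a}$ for $\deg a\le n$ have $v$-adic absolute value at most $\|\kappa\|_v^{1+q^r+\cdots+q^{r(n-1)}}$. Hence $|e_{i,l}|_v\le\|\kappa\|_v$, and so $h(y)\le h(\kappa)+q^{-N}h(P_1,\dots,P_\rho)$.
\end{proof}

The point of Lemma \ref{truncation} is that $\ell$ depends neither on $n$ nor on $x$.

\subsection{Twists of conjugate points}

\begin{lemma}\label{twists}
Let $\sigma$ be an automorphism of $\Kb$ over $\Fb$, let $z\in\Kb^N$ and set $z':=\sigma(z)$. Let $f$ be a polynomial over $\Kb$ of degree at most $\Delta$ in $N'\ge N$ variables, and set $J:=\binom{N'+\Delta}{\Delta}$. Then there are at most $2J^4$ integers $e$ for which there exists an $N'\times N$ matrix $L$ over $\Fq$ such that exactly one of $f(Lz^{q^e})$ and $f(Lz'^{\,q^e})$ is zero.
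\end{lemma}

\begin{proof}
By symmetry it suffices to show that $f(Lz^{q^e})=0\ne f(Lz'^{\,q^e})$ can occur for at most $J^4$ values of $e$.

Embed $\Kb$, over $\Fb$, in an algebraic closure of a Laurent series field over $\Fb$. This gives a valuation $\nu:\Kb^\times\to\mathbb{Q}$ with residue field $\Fb$. The $\Fb$-span of the monomials of degree at most $\Delta$ in $z$ therefore has a basis $\mu_1,\dots,\mu_s$, with $s\le J$, whose valuations are distinct. Let $E$ be the $\Fb$-span of the coefficients of $f$. Then $\nu$ takes at most $J$ values on $E\setminus\{0\}$.

Expand each monomial in $Lz$ in the basis $(\mu_i)$. The same monomial in $Lz'$ has the same expansion in terms of $(\sigma\mu_i)$. Hence there are $\lambda_i\in E$ with
$$f(Lz^{q^e})=\sum_i\lambda_i\mu_i^{q^e},\qquad f(Lz'^{\,q^e})=\sum_i\lambda_i\sigma(\mu_i)^{q^e}.$$
If the second sum is non-zero, then some $\lambda_i$ is non-zero. If in addition the first sum is zero, then two of its non-zero terms have the same valuation, so that
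$$q^e=\frac{\nu(\lambda_i)-\nu(\lambda_{i'})}{\nu(\mu_{i'})-\nu(\mu_i)}$$
for some $i\ne i'$. The right hand side takes at most $J^4$ values.
\end{proof}

\subsection{The proof of Theorem \ref{transport}}\label{pf transport}

\subsubsection{}
We first parametrize $\cV(D,d)$ by a closed set. The coefficient vectors of its members form a constructible subset of $\Af^{m^2}$. By adjoining inverses, this subset is the image of a closed set $Z\subset\Af^a$ under a coordinate projection. For $s\in Z$ we write $f_{s,1},\dots,f_{s,m}$ for the corresponding polynomials and $X_s$ for their zero set. Then $h(X_s)\le h(s)$, and by Lemma \ref{machine}(ii) each $X\in\cV(D,d)$ equals $X_s$ for some $s$ with $h(s)\ll h(X)+1$. Fix $\Delta\ge D+1$ such that $Z$ is cut out in degree at most $\Delta$, and set $J_0:=\binom{a+\Delta}{\Delta}$. The numbers $a$, $\Delta$ and $J_0$ are $O(1)$.

Take $j_0$ as in Lemma \ref{homothety}. We shall choose a large integer $c_1$, and then $c_0$ large in terms of $c_1$. The implied constants below depend on neither. Let $N$ be the least integer with $q^N\ge T^{c_1}$, and set
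$$\eta:=\rho q^{-N}H.$$
Then $N\rho\le c_1T^2$. For large $c_0$ one has $q^N\le T^{c_0}$, and so $\eta\ge T^{-c_0}H\ge1$.

\subsubsection{}
Let $\cN$ be a finite set of integers $n\ge j$ for each of which the implication fails for some $w_n\in\Lambda_{n-j}$. We must bound $|\cN|$.

Write $w_n=\sum_ia_{n,i}\cdot P_i$ with $\deg a_{n,i}\le n-j$. Let $L^{(n)}$ be the $N\rho\times N$ matrix formed by the blocks $L_{a_{n,i}/t^{n-j}}$. By Lemma \ref{homothety}, the point $\omega':=L_{b/t^j}\,\omega$ is conjugate to $\omega$ over $\Fb$. Set
$$\omega_n:=L^{(n)}\omega^{q^{-rn}},\qquad\omega'_n:=L^{(n)}\omega'^{\,q^{-rn}}.$$
These points have height $O(1)$ by (\ref{omega}). By Lemma \ref{truncation}, both
\begin{equation}\label{two errors}
(t^j\cdot w_n)^{q^{-rn}}-\ell(\omega_n)\quad\text{and}\quad(b\cdot w_n)^{q^{-rn}}-\ell(\omega'_n)
\end{equation}
have height $O(\eta)$. The hypothesis on $w_n$ and (\ref{delta}) now give $\delta(\ell(\omega_n))\ll\eta$. Thus there is $s_n\in Z$ with
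$$\ell(\omega_n)\in X_{s_n},\qquad h(\omega_n,s_n)\ll\eta.$$

Let $U$ and $S$ be tuples of $N\rho$ and $a$ variables. Let $\cR$ be the space of polynomials in $\Kb[U,S]$ of degree at most $\Delta$ that vanish at $(\omega_n,s_n)$ for every $n\in\cN$. It contains the equations of $Z$ and the polynomials $f_{S,i}(\ell(U))$. For $z\in\Kb^{N\rho}$, let $\cR(z)\subset\Kb[S]$ be the image of $\cR$ under the substitution $U=z$. Then
\begin{equation}\label{zeros}
\text{every common zero $s$ of $\cR(z)$ satisfies $s\in Z$ and $\ell(z)\in X_s$.}
\end{equation}

\subsubsection{}
We claim that, for large $c_1$, none of the spaces $\cR(\omega'_n)$ with $n\in\cN$ has a common zero.

By Lemma \ref{cramer}, the space $\cR$ has a basis of height $O((N\rho)^\Delta\eta)$. Hence $\cR(\omega'_n)$ is spanned by $J_0$ polynomials whose coefficients have height $O((N\rho)^\Delta\eta)$. Suppose that they have a common zero. Apply Lemma \ref{machine}(ii) to the universal system of $J_0$ equations of degree at most $\Delta$ in $a$ variables, noting that this system does not depend on $N$ or $\rho$. We obtain a common zero $s$ with $h(s)\ll(N\rho)^\Delta\eta$. By (\ref{zeros}), (\ref{two errors}) and (\ref{delta}), it follows that
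$$q^{-rn}\delta(b\cdot w_n)\ll(N\rho)^\Delta\eta\le(c_1T^2)^\Delta\,T^{1-c_1}H.$$
We can fix $c_1$ so large that, for all $T\ge2$, this implies $\delta(b\cdot w_n)<T^{-1}H_n$. That contradicts the choice of $w_n$ and proves the claim.

\subsubsection{}
Choose $R_1,\dots,R_{J_0}\in\cR$ sufficiently general that the polynomials $R_i(z,S)$ span $\cR(z)$ for each of the finitely many points $z=\omega_n$ and $z=\omega'_n$. By Chevalley's theorem, the existence of a common zero of $J_0$ polynomials of degree at most $\Delta$ in $S$ depends only on which members of a fixed finite list of polynomials in their coefficients vanish. Substituting the coefficients of the $R_i(U,S)$ into this list gives $O(1)$ polynomials in $U$, each of degree $O(1)$.

For every $n\in\cN$ the space $\cR(\omega_n)$ has the common zero $s_n$, whereas $\cR(\omega'_n)$ has none. So one of these polynomials in $U$ vanishes at exactly one of $\omega_n$ and $\omega'_n$. Lemma \ref{twists}, with $e=-rn$, gives
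$$|\cN|\ll(N\rho)^{O(1)}\le(c_1T^2)^{O(1)}.$$
Hence $|\cN|\le T^{c_0}$ if $c_0$ is large enough. This completes the proof of Theorem \ref{transport}.

\section{The distribution of large points}\label{large}

In this section we use Theorem \ref{transport} to prove the following precise version of Theorem \ref{th3}.

\begin{theorem}\label{scales}
There is a constant $c=c(\phi,g,D)$ with the following property. Let $X\in\cV(D)$, let $\Gamma\subset\Kb^g$ be a submodule of finite rank $\rho$, let $\Sigma$ be a finite subset of $X^\circ\cap\Gamma_1$ and let $x_0\in\Sigma$. Then the numbers $\hh(x-x_0)$ with $x\in\Sigma$ and $\hh(x-x_0)\ge1$ lie in at most $(\rho+2)^c$ dyadic intervals.
\end{theorem}

\subsection{Moving subvarieties}

In order to argue by induction on dimension, we allow the variety to vary with the point.

\begin{proposition}\label{moving}
For $0\le d\le g$ there is a constant $c=c(\phi,g,D,d)$ with the following property. Suppose given a frame and a real number $T\ge2\rho$ with $H\ge T^c$. Then there are at most $T^c$ integers $n\ge0$ for which there exist $x\in\Lambda_n$ and $X\in\cV(D,d)$ with
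\begin{equation}\label{bad}
x\in X^\circ,\qquad\hh(x)\ge T^{-1}H_n,\qquad h(X)\le T^{-c}H_n.
\end{equation}
\end{proposition}

\begin{proof}
We use induction on $d$, for all $D$ at once. For $Y\in\cV(D,d)$, let $Y^-$ be the union of the irreducible components of $Y$ of dimension less than $d$. By B\'ezout's theorem $Y^-\in\cV(D',d-1)$ for some $D'$ depending only on $g$ and $D$, and Lemma \ref{machine}(ii) gives
\begin{equation}\label{minus}
h(Y^-)\ll h(Y)+1.
\end{equation}
Let $c'$ be the constant for $(D',d-1)$, with $c':=1$ if $d=0$. We shall choose $c_1$, $c_2$ and $c$ in this order, each large in terms of the preceding ones and of $c'$ and $c_0$. The implied constants below do not depend on these choices. As $T\ge2$, they can be absorbed by increasing exponents.

Let $j$ be the least integer with $q^{rj}\ge T^{c_1}$. We may assume that $j\ge j_0+g$. We discard the integers $n$ with $q^{r(n-j)}<T^c$, of which there are at most $3cT$. For each $a\in A$ with $\deg a\le g$ we also discard the exceptions to Theorem \ref{transport}, applied with $b=t^j+a$ and with $T^{c_2}$ in place of $T$. These number at most $q^{g+1}T^{c_0c_2}$ in total.

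Now suppose that (\ref{bad}) holds for an integer $n$ that has not been discarded. Division with remainder by $t^j$ gives
$$x=t^j\cdot w+y,\qquad w\in\Lambda_{n-j},\quad y\in\Lambda_j.$$
Here $\hh(y)\le\rho H_j\le T^{1-c}H_n$. Since $\hh(w)=q^{-rj}\hh(x-y)$ and $\hh(w)\le\rho H_{n-j}$, we have
\begin{equation}\label{size w}
T^{-c_1-1}H_n\ll\hh(w)\le T^{1-c_1}H_n.
\end{equation}
By (\ref{delta}) one has $\delta(t^j\cdot w)\ll T^{1-c}H_n$, and so $\delta(t^j\cdot w)<T^{-c_0c_2}H_n$ for large $c$. Theorem \ref{transport}, followed by translation by $y$, therefore gives for each $a$ of degree at most $g$ a variety $X_a\in\cV(D,d)$ with
$$x+a\cdot w\in X_a,\qquad h(X_a)\ll T^{-c_2}H_n.$$
For $z\in\Kb^g$ we set
$$Y_z:=X\cap\bigcap_{\deg a\le g}(X_a-a\cdot z),$$
so that $x\in Y_w$.

Let $E$ be the set of $z$ for which $Y_z$ has local dimension $d$ at some point of $X^\circ$. We claim that $E$ is finite. If $z\in E$, then $Y_z$ contains a $d$-dimensional component $W$ of $X$ that meets $X^\circ$, and each $W+a\cdot z$ is a component of $X_a$. There are finitely many possibilities for this collection of components. Two points $z$ that give the same collection differ by an element of $G^\flat$, where $G$ is the stabilizer of $W$. Since $W$ meets $X^\circ$, the group $G$ contains no non-zero algebraic submodule, and so $G^\flat$ is finite by Lemma \ref{coset lemma}(i). This proves the claim.

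By Lemma \ref{coset lemma}(ii), the set $E$ depends constructibly on the coefficients of $X$ and of the $X_a$. So Lemma \ref{machine}(i) shows that its points have height $O(T^{-c_2}H_n)$. If $c_2$ is large in terms of $c_1$, then the lower bound in (\ref{size w}) implies that $w\notin E$.

It follows that $d\ge1$ and $x\in Y_w^-$. As $Y_w^-\subset X$, we even have $x\in(Y_w^-)^\circ$. By (\ref{translate}), (\ref{minus}) and the upper bound in (\ref{size w}),
$$h(Y_w^-)\ll T^{1-c_1}H_n.$$
Hence $h(Y_w^-)\le T^{-c'}H_n$ if $c_1$ is large in terms of $c'$. By the inductive hypothesis this can happen for at most $T^{c'}$ integers $n$. Finally, $3cT+q^{g+1}T^{c_0c_2}+T^{c'}\le T^c$ for large $c$.
\end{proof}

\subsection{The proof of Theorem \ref{scales}}

Replacing $\Gamma$ by its division hull, we may assume that it is divisible. After translation we have $x_0=0$ and $\Sigma\subset X^\circ\cap\Gamma_2$.

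\subsubsection{}
We first remove the dependence on the height of $X$. For $R\ge1$ set
$$X_R:=X\big(\{x\in\Sigma:\hh(x)\le R\}\big)\subset X.$$
Then $h(X_R)\ll R$ by Lemma \ref{cramer}. The $X_R$ increase with $R$ and take at most $m$ values. Each value is first attained at some $R$, because $\Sigma$ is finite. If $x\in\Sigma$ and $\hh(x)\ge1$, then $x$ lies in $X_{\hh(x)}$, and hence in $X_R$ for one of these numbers $R$ with $R\le\hh(x)$.

It is therefore enough to fix $R\ge1$ and to bound the number of dyadic intervals that contain $\hh(x)$ for some $x\in\Sigma\cap X_R$ with $\hh(x)\ge R$. Any such $x$ lies in $X_R^\circ$.

\subsubsection{}
Let $c\geq 1$ now denote the constant of Proposition \ref{moving} for $d=g$, and set
$$T:=2q^r(\rho+1),\qquad H:=T^cR,\qquad H_n:=q^{rn}H.$$
For a large constant $C$, we discard the points with $\hh(x)<CT^{c+1}H$. They account for $O(\log T)$ intervals. We may assume that some points remain.

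For each remaining $x$, choose $\gamma_x\in\Gamma$ with $\hh(x-\gamma_x)\le2$, and define $n=n_x$ by $H_{n-1}<\hh(\gamma_x)\le H_n$. Then $q^{rn}\ge CT^{c+1}/2$. Choose $z_x\in\Gamma$ with $t^n\cdot z_x=\gamma_x$, so that $\hh(z_x)\le H$.

Among the points $z_x$, choose a basis $P_1,\dots,P_{\rho'}$ of their span in $\Gamma\otimes_AF$ whose determinant (with respect to a fixed basis of the span) has maximal absolute value. Together with $H$ it is a frame, and $1\le\rho'\le\rho$. By Cramer's rule,
$$z_x=\sum_i\beta_iP_i\ \text{ in }\Gamma\otimes_AF,\qquad|\beta_i|\le1.$$
Let $a_i$ be the polynomial part of $\beta_it^n$, and set $x':=\sum_ia_i\cdot P_i\in\Lambda_n$. Then $\hh(x'-\gamma_x)\le\rho H$. The variety $X':=X_R+(x'-x)$ therefore satisfies
$$x'\in X'^{\,\circ},\qquad\hh(x')\ge H_{n-1}-\rho H,\qquad h(X')\ll TH.$$
If $C$ is large, then $x'$ and $X'$ satisfy (\ref{bad}). So $n_x$ takes at most $T^c$ values. Each value accounts for $O(1)$ dyadic intervals, and Theorem \ref{scales} follows.

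\section{Small points}\label{small}

The aim of this section is to prove the following gap principle.

\begin{proposition}\label{gap}
There are constants $\epsilon_0\in(0,1]$ and $M$, depending only on $\phi$, $g$ and $D$, such that for each $X\in\cV(D)$ every finite subset of $X^\circ$ of diameter at most $\epsilon_0$ has at most $M$ elements.
\end{proposition}

The methods used here are known. We reduce the Bogomolov property to the Manin--Mumford property, much as is done for split endomorphisms of $(\PP^1)^g$ in \cite{GNY} (compare also \cite{XY}). We then make the result uniform in the manner of \cite{BZ,scanlon2}.

\subsection{The Bogomolov property}

Let $\Lb_0$ be the bundle $\mathcal{O}(1)$ on $\PP^1_K$ with the canonical adelic metric of $\phi_t$. Write $\Lb_1,\dots,\Lb_g$ for its pullbacks to $(\PP^1)^g$ and set $\Lb:=\sum_i\Lb_i$. On $\Kb^g$ the height attached to $\Lb$ lies between $\hh$ and $g\hh$.

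Let $Y\subset(\PP^1)^g$ be a geometrically irreducible closed subvariety of dimension $n$ over a finite extension of $K$. We call $Y$ \emph{small} if $\Lb^{n+1}\cdot Y=0$. A sequence of points of $Y$ is \emph{generic} if each proper closed subset contains only finitely many of its terms. We use the following standard facts, in which $v$ runs over the places of the field of definition.
\begin{itemize}
\item[(a)] (Nefness and Zhang's inequalities.) All the numbers $\Lb_{i_0}\cdots\Lb_{i_n}\cdot Y$ are non-negative, and $Y$ is small if and only if it has a generic sequence of points whose heights tend to zero.
\item[(b)] (Yuan's equidistribution theorem.) For each $v$, the Galois orbits of such a sequence equidistribute in the Berkovich space of $Y$ to the probability measure $\mu_{Y,v}:=c_1(\Lb|_Y)_v^n/\deg_LY$.
\item[(c)] (The induction formula.) If $s$ is a non-zero section of $L_i^{\otimes e}$ on $Y$, then $\log\|s\|_v$ is $\mu_{Y,v}$-integrable and
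$$\Lb^n\cdot\dv(s)=e\,\Lb^n\cdot\Lb_i\cdot Y+\deg_LY\sum_v\int\log\|s\|_v\,d\mu_{Y,v}.$$
\end{itemize}
For (a) and (b) over function fields see \cite{gubler} and \cite[Ch.~5]{YZ}, and for (c) see \cite{CT}.

\begin{lemma}\label{bogomolov}
If an irreducible closed subset $W$ of $\Kb^g$ is not a coset, then there are $\epsilon>0$ and a dense open subset of $W$ on which $\hh>\epsilon$.
\end{lemma}

\begin{proof}
We first show, by induction on $n$, that the points of height zero are dense in every small variety $Y$. This is clear if $n=0$. If $n>0$, choose a coordinate $x_i$ that is non-constant on $Y$. It maps a generic sequence in $Y$ with heights tending to zero to such a sequence in $\PP^1$. By (b), the image of $\mu_{Y,v}$ under $x_i$ is thus $\mu_{\PP^1,v}$.

For non-zero $a\in A$, regard $\phi_a$ as a section of $L_0^{\otimes e}$ with $e=|a|^r$, and let $s$ be its pullback to $Y$ under $x_i$. The zeros of $\phi_a$ have height zero, and so $\PP^1$ is small. Applying (c) on $\PP^1$ gives
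$$\sum_v\int\log\|s\|_v\,d\mu_{Y,v}=\sum_v\int\log\|\phi_a\|_v\,d\mu_{\PP^1,v}=0.$$
By (a) we also have $0\le\Lb^n\cdot\Lb_i\cdot Y\le\Lb^{n+1}\cdot Y=0$. Hence (c) gives $\Lb^n\cdot\dv(s)=0$, and by (a) every geometric component of $\dv(s)$ is small. As $a$ varies, these components are dense in $Y$. This completes the induction.

Now suppose that the conclusion of the lemma fails. Since $\Kb$ is countable, (a) shows that the closure of $W$ is small. So the points of height zero are dense in $W$. The polynomial $\phi_t$ is not conjugate to one over $k$, because its multiplier at the fixed point $0$ is $\theta$. For such a polynomial, Benedetto \cite{benedetto} proves that every point of canonical height zero is preperiodic. Thus the torsion points are dense in $W$. By Scanlon's theorem \cite{scanlon}, an irreducible subvariety with a dense set of torsion points is a coset, which is a contradiction.
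\end{proof}

\subsection{The proof of Proposition \ref{gap}}

Consider the set
$$Z:=\{(y,x)\in(\Kb^g)^m\times\Kb^g: x\in X(\{y_1,\dots,y_m\})^\circ\}.$$
It is constructible by Lemma \ref{coset lemma}(ii). We claim that, for some $\epsilon\in(0,1]$, the points of $Z$ of canonical height at most $\epsilon$ are covered by finitely many non-empty subsets $U_i$ of $Z$, each open in a translate of an algebraic submodule $B_i$ of $\Kb^{g(m+1)}$.

In fact this holds for any constructible set $Z$, by Noetherian induction on its closure. Let $W$ be a component of the closure. Then $Z$ contains a dense open subset $U$ of $W$ that meets no other component. If $W$ is a coset, take $U$ as one of the $U_i$. If not, use Lemma \ref{bogomolov} to shrink $U$ so that $\hh$ has a positive lower bound on it. In either case one continues with $Z\setminus U$.

Set $G_i:=\{x\in\Kb^g:(0,x)\in B_i\}$ and let $G_i^0$ be its identity component, which is an algebraic submodule. Choose $(y,x)\in U_i$. Then a dense open subset of $x+G_i^0$, and hence all of it, lies in $X(\{y_1,\dots,y_m\})$. The definition of $Z$ forces $G_i^0=0$. So $M:=\sum_i|G_i|$ is finite.

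Set $\epsilon_0:=\epsilon/(m+1)$, and let $\Sigma\subset X^\circ$ be non-empty with $\diam\Sigma\le\epsilon_0$. After translation we may assume that $0\in\Sigma$. Choose $y\in\Sigma^m$ with $X(\{y_1,\dots,y_m\})=X(\Sigma)$. For each $x\in\Sigma$, the point $(y,x)$ lies in $Z$ and has canonical height at most $\epsilon$, so it lies in some $U_i$. The fibre of $U_i$ over $y$ has at most $|G_i|$ points, and therefore $|\Sigma|\le M$.

\section{The uniform bounds}\label{counting}

In this section we combine Theorem \ref{scales} with Proposition \ref{gap}.

\subsection{Statement of the results}

\begin{theorem}\label{algebraic}
There are positive constants $\epsilon$ and $c$, depending only on $\phi$, $g$ and $D$, such that for every $X\in\cV(D)$ over $\Kb$ and every submodule $\Gamma\subset\Kb^g$ of finite rank $\rho$ one has
\begin{itemize}
\item[(i)] $|X^\circ\cap\Gamma_\epsilon|\le\exp((\rho+2)^c)$, and
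\item[(ii)] $|X^{\circ\circ}\cap\Gamma_\epsilon|\le c^{\rho+1}$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{main}
There is a constant $c=c(\phi,g,D)$, independent of $\Omega$, such that the following hold for every $X\in\cV(D)$ over $\Omega$ and every submodule $\Gamma\subset\Omega^g$ of finite rank $\rho$.
\begin{itemize}
\item[(i)] The set $X\cap\Gamma$ is covered by at most $\exp((\rho+2)^c)$ cosets that lie in $X$.
\item[(ii)] One has $|X^{\circ\circ}\cap\Gamma|\le c^{\rho+1}$.
\end{itemize}
\end{theorem}

\subsection{The proof of Theorem \ref{algebraic}}

Take $\epsilon_0$ and $M$ as in Proposition \ref{gap}, and set $\epsilon:=\epsilon_0/8$.

\begin{lemma}\label{covering}
Let $l\ge1$ be an integer. Every finite subset $\Sigma$ of $\Gamma_\epsilon$ of diameter at most $R$ can be divided into at most $q^{6l\rho}$ parts of diameter at most $\max(2^{-l}R,\epsilon_0)$.
\end{lemma}

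\begin{proof}
By iteration it suffices to treat the case $l=1$ and $R\ge\epsilon_0$. The function $\hh$ extends by continuity to $\Gamma\otimes_AF_\infty$, and its zeros form a subspace. On the quotient, closed balls of positive radius are compact and have positive Haar measure. Multiplication by $t$ multiplies radii by $q^r\ge2$ and measures by at most $q^\rho$.

For $x\in\Sigma$ choose $\gamma_x\in\Gamma$ with $\hh(x-\gamma_x)\le\epsilon$. Take a maximal set of these points whose mutual distances exceed $R/8$. The balls of radius $R/16$ around them are disjoint and lie in one ball of radius $3R$. Since $48\le2^6$, there are at most $q^{6\rho}$ of them. Assign each $x$ to a chosen point within distance $R/8$ of $\gamma_x$. The resulting parts have diameter at most $R/4+2\epsilon\le R/2$.
\end{proof}

\subsubsection{}
To prove claim (i), let $\Sigma_0$ be a non-empty finite subset of $X^\circ\cap\Gamma_\epsilon$. As long as $R_i:=\diam\Sigma_i$ exceeds $\epsilon_0$, divide $\Sigma_i$ as in Lemma \ref{covering} with $l=3$, and let $\Sigma_{i+1}$ be a largest part. The process ends with a set $\Sigma_s$ of diameter at most $\epsilon_0$. By Proposition \ref{gap},
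$$|\Sigma_0|\le Mq^{18\rho s}.$$
Fix $x_0\in\Sigma_s$. For each $i<s$, the set $\Sigma_i$ contains a point whose distance from $x_0$ lies in $[R_i/2,R_i]$. These distances exceed $\epsilon_0/2$. They lie in distinct dyadic intervals, since $R_{i+1}\le R_i/8$ for $i<s-1$. Theorem \ref{scales} therefore gives $s\le(\rho+2)^{O(1)}$, and claim (i) follows.

\subsubsection{}
For claim (ii) we use a form of Mumford's gap principle, following the pattern of \cite{remond,GGK}. Let $\Sigma$ be a non-empty finite subset of $X^{\circ\circ}\cap\Gamma_\epsilon$. We may replace $X$ by $X(\Sigma)$. Call a subset $\Sigma'$ of $\Sigma$ \emph{full} if $X(\Sigma')=X$.

We shall divide $\Sigma$ into at most $c_1^{\rho+1}$ parts, with $c_1=O(1)$, each of which either has diameter at most $\epsilon_0$ or is not full. This suffices. Indeed, one can repeat the division on the parts of larger diameter, and the variety becomes strictly smaller each time. After at most $m$ rounds every part has diameter at most $\epsilon_0$, so that $|\Sigma|\le Mc_1^{m(\rho+1)}$.

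Choose a full subset of least diameter $R_0$, and let $x_0$ be one of its points. Suppose that $\Sigma'$ is full and $x\in\Sigma'$. By Lemma \ref{cramer}, both $X-x_0$ and $X-x$ have height $O(\diam\Sigma'+1)$. Since $X^{\circ\circ}$ is non-empty, the stabilizer of $X$ is finite, so only finitely many translations carry one of these varieties to the other. Lemma \ref{machine}(i) thus gives a constant $C\ge1$ with $C=O(1)$ such that
\begin{equation}\label{mumford}
\hh(x-x_0)\le C(\diam\Sigma'+1).
\end{equation}

Set $R:=\max(R_0,1)$. By Lemma \ref{covering}, the points $x\in\Sigma$ with $\hh(x-x_0)\le4CR$ can be divided into $q^{O(\rho)}$ parts of diameter at most $\max(\epsilon_0R/2,\epsilon_0)$. If such a part has diameter greater than $\epsilon_0$, then $R=R_0$ and its diameter is less than $R_0$. So it is not full.

For the other points, Theorem \ref{scales} shows that $\hh(x-x_0)$ lies in one of $(\rho+2)^{O(1)}$ dyadic intervals $[S,2S)$, each with $S>2C$. The points belonging to one interval form a set of diameter at most $4S$. It can be divided into $q^{O(\rho)}$ parts of diameter at most $\max(S/(4C),\epsilon_0)$. A part of diameter at most $S/(4C)$ is not full, since otherwise (\ref{mumford}) would give $S\le S/4+C<S$. This gives the required division and completes the proof of Theorem \ref{algebraic}.

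\subsection{The proof of Theorem \ref{main}}

Let $x_1,\dots,x_s$ be distinct points of $X^\circ\cap\Gamma$. Consider the following conditions on a variety $X'\in\cV(D)$ and points $x'_1,\dots,x'_s$: the points are distinct, they lie in $X'^{\,\circ}$, and they satisfy a finite set of generators for the $A$-linear relations among the $x_i$. By Lemma \ref{coset lemma}(ii), these conditions define a constructible set over $\Kb$. It has a point over $\Omega$, and hence one over $\Kb$. The resulting $x'_i$ generate a module of rank at most $\rho$, so Theorem \ref{algebraic}(i) gives
\begin{equation}\label{isolated}
|X^\circ\cap\Gamma|\le\exp((\rho+2)^c).
\end{equation}
The same argument with $X^{\circ\circ}$ proves claim (ii).

For claim (i), Lemma \ref{coset lemma}(iii) reduces us to fixing $B\in\mathcal{B}$ and counting the translates of $B$ that meet $\Gamma$ and are maximal cosets in $X$. Choose a coordinate projection $\Omega^g\to\Omega^{\dim B}$ that is surjective on $B$, and let $B'$ be its kernel. Then $B+B'=\Omega^g$ and $B\cap B'$ is finite. Set
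$$X_B:=B'\cap\bigcap_{y\in B}(X-y)\in\cV(D),\qquad\Gamma_B:=B'\cap(\Gamma+B).$$
The map $\Gamma_B\to(\Gamma+B)/B$ has finite kernel, so $\Gamma_B$ has rank at most $\rho$.

Each coset to be counted has the form $x+B$ with $x\in X_B\cap\Gamma_B$. If $x+B_1\subset X_B$ for a non-zero algebraic submodule $B_1$, then $B_1\subset B'$, and $x+B+B_1$ would be a strictly larger coset in $X$. Hence $x\in X_B^\circ$. Claim (i) now follows by applying (\ref{isolated}) to $X_B$ and $\Gamma_B$ and increasing $c$.

\begin{remark}\label{sharp}
The bound in Theorem \ref{main}(i) must grow at least exponentially with $\rho$. The curve $y=x^q$ is an $\Fq$-subspace of $\Omega^2$. It is not a coset, since $\theta^q\ne\theta$ implies that $\tau$ does not commute with $\phi_t$. Any $\rho$ of its points that are linearly independent over $\Fq$ generate a module of rank at most $\rho$ that meets the curve in at least $q^\rho$ points.
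\end{remark}

\begin{remark}
Theorem \ref{main}(i) does not extend unchanged to products of different Drinfeld modules (for obstructions of this kind see \cite{demangos}). Take $\psi_t=(\theta^{1/q}+\tau)^q$ and $\phi_t=\theta+\tau$. Since $\tau(\theta^{1/q}+\tau)=(\theta+\tau)\tau$, the torsion points of $\psi\times\phi$ are dense in the curve $y=x^q$. However, this curve is not a submodule, because $\psi$ and $\phi$ have different ranks.
\end{remark}

\end{document}
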